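\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\fp}{\mathfrak p}
\newcommand{\rd}{\mathrm d}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\PCY}{\mathcal{P}re\mathcal{CY}}

\begin{document}
\sloppy

\title{On the cohomology of $\cM_g$ in degrees near $2g$\\ and derivations of the properad of pre-CY algebras}
\author{Claude}
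\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every integer $j$, the dimension of $H^{2g+j}(\cM_g;\Q)$ grows faster than any polynomial in $g$. The classes responsible for this growth are iterated brackets of the Hodge classes $\la_h\la_{h-1}$ and $\kappa_1\la_h\la_{h-1}$. We detect them by a morphism, built from double ramification cycles, from the weight complex of $\cM_g$ to a Koszul complex of the Hopf hierarchy.

As an application we show that every cohomology group of the derivation complex of the dg properad of degree $3$ pre-CY algebras is infinite-dimensional.

\smallskip
\noindent{\sc Mathematics Subject Classifications}. 14H10, 18G85, 18M70, 37K10

\noindent{\sc Key words}. Moduli spaces of algebraic curves, double ramification cycle, properad, pre-Calabi-Yau algebra.
\end{abstract}

\maketitle

\section{\bf Introduction}

Pre-CY algebras \cite{KTV} are non-commutative counterparts of shifted Poisson structures. Those of degree $d$ are the representations of a dg free properad $\PCY_d$ of ribbon graphs. Their universal deformations and symmetries are described by the complex $\Der(\PCY_d)$ of derivations of the genus completion of this properad. Merkulov \cite{M1}, \cite[\S 3]{M2} constructed a genus preserving monomorphism
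\begin{equation}\label{mono}
\prod_{g\geq 1}H_c^{j-1+2g(d-1)}(\cM_{g,1})\longrightarrow H^j(\Der(\PCY_d)).
\end{equation}

How large is the left hand side for a given $j$? The group $H^i_c(\cM_{g,1})$ vanishes unless $2g-1\leq i\leq 6g-4$, so infinitely many genera can contribute only for $d=2,3,4$. For $d=2$ one is at a bounded distance from the virtual cohomological dimension, where graph complexes produce exponentially many classes \cite{CGP,PW1,PW2}. For $d=4$ one is in the stable range \cite{MWe}. The remaining case $d=3$ is the one in which both the product and the coproduct have degree zero. By Poincar\'e duality it concerns the cohomology of moduli spaces of genus $g$ curves in degrees $2g+\mathrm{const}$.

Little is known in these degrees. Graph complexes of a fixed weight only reach degrees $\geq 3g-\mathrm{const}$. Tautological classes on $\cM_g$ have even degree and vanish above degree $2g-4$ \cite{Lo}. Loci of double covers give some non-tautological algebraic classes \cite{vZ,A+}, and Tommasi \cite{T} found a class in $H^5(\cM_4)$; see \cite{La} for a recent survey. We know of no published lower bound for $\dim H^{2g+j}(\cM_g)$, with $j$ fixed, which tends to infinity with $g$. Our main purpose is to prove the following.

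\subsection{Main Theorem}\label{main} {\it For any integers $r\geq 2$ and $0\leq m\leq r$ there is a constant $C>0$ such that
$$
\dim \gr^W_{2g-6+2r-2m}H^{2g-5+r-2m}(\cM_g)\ \geq\ C\,g^{r-1}
$$
for all sufficiently large $g$.}

\smallskip

The weight exceeds the degree by $r-1$, so none of these classes is algebraic. Given $j\in\Z$, we can take any $r\geq\max(2,|j+5|)$ with $r\equiv j+5 \bmod 2$ and put $m=(r-5-j)/2$. This gives

\subsection{Corollary}\label{cor1} {\it For every $j\in\Z$ the dimension of $H^{2g+j}(\cM_g)$ grows faster than any polynomial in $g$.}

\smallskip

The universal curve $\cM_{g,1}\to\cM_g$ is proper, so $H_c^{4g-1+j}(\cM_g)$ embeds into $H_c^{4g-1+j}(\cM_{g,1})$. The former group is dual to $H^{2g-5-j}(\cM_g)$. Hence (\ref{mono}) implies

\subsection{Corollary}\label{cor2} {\it For every $j\in\Z$ the group $H^j(\Der(\PCY_3))$ is infinite-dimensional, and the dimension of its genus $g$ part grows faster than any polynomial in $g$.}

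\smallskip

In particular, this applies to the infinitesimal homotopy automorphisms ($j=0$) and to the first order deformations ($j=1$) of $\PCY_3$.

\subsection{On the method} In \S 2 we write down cocycles in the weight complex of $\cM_g$, supported on trees with $r$ vertices of positive genus. They are iterated brackets for the operation of joining two graphs by an edge (cf.\ \cite{PW2}). We then map the weight complex to a Koszul complex of the Hopf hierarchy $\p u/\p t_d=u^du_x/d!$. This extends to non-pure classes the construction of the double ramification hierarchy by Buryak \cite{B} and Buryak--Rossi \cite{BR}, and it rests on the relations of Buryak, Shadrin, Spitz and Zvonkine \cite{BSSZ}.

The main difficulty is that the space of coboundaries in the Koszul complex is far larger than our space of cocycles. In \S 3 we prove a vanishing theorem which removes almost all of these coboundaries. In \S 4 the remaining problem is reduced to the non-vanishing of the socle of a complete intersection. The proof gives no upper bounds, and we do not compare our bracket with the bracket of ribbon graphs.

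\subsection{Some notation} Cohomology is taken with rational coefficients. We write $[n]=\{1,\ldots,n\}$, $a_I=\sum_{i\in I}a_i$ and $R_n=\Q[a_1,\ldots,a_n]$. We put $\phi_d(u)=u^d/d!$ and $\phi[U,V]=(\phi(V)-\phi(U))/(V-U)$. The symbols $p_k$ and $e_k$ stand for the power sums and the elementary symmetric functions of three variables $a_0,a_1,a_2$ with sum zero. Finally $c_g=|B_{2g}|/(2g)!\neq0$, where $B_{2g}$ is the Bernoulli number. The integers $r\geq2$ and $0\leq m\leq r$ are fixed, except that $r$ is arbitrary in \S\ref{sPhi} and \S\ref{chain}.

\section{\bf The weight complex of $\cM_g$ and the Hopf hierarchy}

\subsection{Reminder on the weight complex} Let $g\geq2$. For a stable graph $\Ga$ of genus $g$ without legs, let $\bM_\Ga$ be the product of the moduli spaces of its vertices. Let $\ell_e$ be the coordinates (edge lengths) on $\R^{E(\Ga)}$, and put $\ell=\sum\ell_e$. Define $G_g^p$ as the space of families
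$$
\om=(\om_\Ga),\qquad \om_\Ga\in H^\bullet(\bM_\Ga)\ot\Lambda^p\langle \rd\ell_e\rangle,
$$
with the following property. For every isomorphism or edge contraction $\Ga\to\Ga'$, setting the contracted $\rd\ell_e$ to zero in $\om_\Ga$ gives the pull-back of $\om_{\Ga'}$. The differential is $\delta\om=\rd\ell\wedge\om$.

Such a family amounts to its values on graphs with $p$ edges. Hence $G_g$ is the first page of Deligne's weight spectral sequence, also known as the Getzler--Kapranov complex (see \cite[\S2]{PW1}). The $p$-th cohomology of its part with coefficients in $H^w$ is $\gr^W_wH_c^{w+p}(\cM_g)$.

\subsection{Tree cocycles}\label{trees} For $g\geq2$ the classes
$$
x^0_g=\la_g\la_{g-1},\qquad x^1_g=\kappa_1\la_g\la_{g-1}
$$
on $\bM_g$ vanish on the boundary \cite[Lemma 1]{F}. We use the same symbols for their pull-backs to $\bM_{g,n}$. Put $\nu_j=1$ for $j\leq m$ and $\nu_j=0$ for $m<j\leq r$. Let $W$ be the graded space spanned by the monomials
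$$
h=z_1^{2g_1}\cdots z_r^{2g_r},\qquad g_j\geq2 .
$$
To such a monomial we attach $\om_h\in G_g^{r-1}$, where $g=\sum g_j$. It vanishes on $\Ga$ unless $\Ga$ is a tree with exactly $r$ vertices of positive genus. On such a tree it equals
$$
\sum\ \bigotimes_{j=1}^r\frac{x^{\nu_j}_{g_j}}{c_{g_j}}\ot \rd L_2\wedge\ldots\wedge \rd L_r .
$$
The sum is over the numberings of these vertices in which the $j$-th one has genus $g_j$. The function $L_j$ is the distance from the vertex $j$ to the subtree spanned by the vertices $1,\ldots,j-1$.

This family is compatible with contractions. Indeed, the classes $x^\nu_{g_j}$ vanish on the boundary, and a contraction merging two vertices $i<j$ kills $L_j$. All leaves of $\Ga$ have positive genus, so $L_2+\ldots+L_r=\ell$ and $\delta\om_h=0$. We obtain a linear map
\begin{equation}\label{classes}
W_{2g}\longrightarrow\gr^W_{4g-2r+2m}H_c^{4g-r-1+2m}(\cM_g),\qquad h\mapsto[\om_h].
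\end{equation}
Its target is dual to the group in the Main Theorem. We shall prove that its rank is at least $Cg^{r-1}$.

\subsection{Reminder on double ramification cycles} For integers $a_1,\ldots,a_n$ with sum zero, let $\DR_g(a)$ be the double ramification cycle in $\bM_{g,n}$. It has codimension $g$ and is polynomial in $a$ \cite{Sp}. One has $\DR_0(a)=1$ and $\DR_g(0)=(-1)^g\la_g$. The cycle is pulled back when a point of weight zero is added, and it restricts to a separating divisor as the product of two such cycles. By \cite[Proposition 9]{JPPZ},
\begin{equation}\label{two}
\int_{\DR_g(a,-a)}\la_g\la_{g-1}=\frac{c_g}{2g}\,a^{2g}.
\end{equation}

A {\it splitting} consists of a decomposition $[n]=I\sqcup J$, positive integers $k_1,\ldots,k_p$ with sum $a_I$ (where $p\geq1$), and genera with $g_1+g_2+p-1=g$. It defines the boundary cycle
$$
S=\frac{k_1\cdots k_p}{p!}\ \DR_{g_1}(a|_I,-k_1,\ldots,-k_p)\boxtimes\DR_{g_2}(a|_J,k_1,\ldots,k_p).
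$$
Put $\chi_1=2g_1-2+|I|+p$ and $\chi_2=2g_2-2+|J|+p$. We use two relations from \cite{BSSZ}, in which the sums are over splittings:
\begin{align}
\sum_{s\in I,\,t\in J}S&=\sum_{t\in I,\,s\in J}S&&\text{if } a_s=a_t=0,\label{comm}\\
(2g-2+n)\,a_s\psi_s\DR_g(a)&=\sum_{s\in I}\chi_2S-\sum_{s\in J}\chi_1S&&\text{if } a_s\neq0.\label{psi}
\end{align}
The first one is the relation which makes the Hamiltonians of \cite{B,BR} commute.

\subsection{The Hopf hierarchy} Let $\cA=\Q[u,u_1,u_2,\ldots]$, with $u_0=u$ and the derivation $\p u_i=u_{i+1}$. Let $\cA_n$ be its part of degree $n$ and $\cA_+=\bigoplus_{n\geq1}\cA_n$. We identify $\cA_n$ with $R_n^{\bS_n}$, so that the symmetric polynomial $\sum f_{i_1\ldots i_n}a_1^{i_1}\cdots a_n^{i_n}$ corresponds to $\frac1{n!}\sum f_{i_1\ldots i_n}u_{i_1}\cdots u_{i_n}$. Thus $\cA_n$ is graded by the degree in $a$, and $\p$ acts on it as multiplication by $a_1+\ldots+a_n$.

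For a polynomial $\phi$, let $\p_\phi$ be the derivation commuting with $\p$ such that $\p_\phi u=\phi(u)u_1$. These derivations commute with each other. Put $\p_d=\p_{\phi_d}$ and
$$
D_d=\p_d-\phi_d(u)\,\p,\qquad d\geq1 .
$$
The $D_d$ are commuting derivations as well. On symmetric polynomials they act by
\begin{equation}\label{Dd}
(D_df)(a)=\sum_{|I|=d+1}a_I\,f(a_I,a|_{I^c})-\sum_{|I|=d}a_{I^c}\,f(a|_{I^c}).
\end{equation}

Note that $\ker D_1=\Q[u]$. Indeed, $D_1u=0$, $D_1u_1=u_1^2$, and $D_1u_k=(k+1)u_1u_k+\ldots$ for $k\geq2$, where the omitted terms involve only lower derivatives. So $D_1$ multiplies the lexicographically leading monomial of any element outside $\Q[u]$ by a positive multiple of $u_1$.

\subsection{The morphism $\Phi$}\label{sPhi} Fix positive integers $a_1,\ldots,a_n$ and put $a_0=-a_{[n]}$. A {\it flow graph} is a connected stable graph $\Ga$ of genus $g$ with the vertex set $[r]$, equipped with
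\begin{itemize}
\item legs $0,1,\ldots,n$ of weights $a_0,\ldots,a_n$, and one more leg $s_v$ of weight zero at each vertex $v$;
\item a direction and a positive integer $k_e$ on each edge, such that there are no directed cycles.
\end{itemize}
An edge has weight $-k_e$ at its source and $k_e$ at its target. We require the weights at each vertex $v$ to sum to zero, so that they define a cycle $\DR_v$.

For an edge $e$ going from $v$ to $w$ consider the linear function $\ell_e=y_v-y_w$ on $\R^r/\R(1,\ldots,1)$. Let $C_\Ga$ be the cone on which all $\ell_e\geq0$, and put $\ell=\sum\ell_e$. The cone has dimension $r-1$, and $\ell>0$ on it away from the origin. We orient it by the contraction of $\rd y_1\wedge\ldots\wedge\rd y_r$ with $(1,\ldots,1)$.

Forgetting all legs and stabilizing gives a graph $\Ga^{st}$. Each of its edges is a chain of edges of $\Ga$, and we give it the total length of that chain. Pulling back $\om_{\Ga^{st}}$, we obtain from $\om\in G_g$ a constant form $\om_\Ga$ on $C_\Ga$ with values in $H^\bullet(\bM_\Ga)$. For $\om\in G_g^{r-1}$ and $d_1,\ldots,d_r\geq1$ define
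\begin{equation}\label{Phi}
\Phi(\om)(d_1,\ldots,d_r)=\sum_\Ga\frac{\prod_ek_e}{|\mathrm{Aut}\,\Ga|}\int_{C_\Ga}e^{-\ell}\int_{\prod_v\DR_v}\om_\Ga\prod_v\psi_{s_v}^{d_v}.
\end{equation}

This is a symmetric polynomial in $a_1,\ldots,a_n$. To see it, fix the underlying directed graph. Its only sink must be the vertex carrying the leg $0$. The integral is a polynomial in the $a_i$ and $k_e$, and the factor $\prod k_e$ allows us to include the values $k_e=0$. Now sum over the outgoing weights one vertex at a time, using that $\sum_{k_1+\ldots+k_p=A}Q(k)$ is a polynomial in $A\geq0$ for any polynomial $Q$.

For dimension reasons only finitely many $n$ contribute. Thus $\Phi(\om)(d_1,\ldots,d_r)\in\cA_+$.

\subsection{Theorem}\label{chain} {\it For $\om\in G_g^{r-2}$ one has}
$$
\Phi(\delta\om)(d_1,\ldots,d_r)=\sum_{v=1}^r(-1)^{v-1}D_{d_v}\Phi(\om)(d_1,\ldots,\widehat{d_v},\ldots,d_r).
$$

\begin{proof}
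Replace $e^{-\ell}\om_\Ga$ in (\ref{Phi}) by $\rd(e^{-\ell}\om_\Ga)=-e^{-\ell}\rd\ell\wedge\om_\Ga$. We first show that the result is zero.

A facet of $C_\Ga$ is given by $y_v=y_w$, where $v$ and $w$ are joined by an edge but by no longer directed path. It is the cone of the acyclic graph $\Ga'$ obtained by contracting all edges between $v$ and $w$. On this facet $\om_\Ga$ is the pull-back of $\om_{\Ga'}$. Conversely, every splitting of the merged vertex of $\Ga'$ which separates $s_v$ from $s_w$ arises in this way. The orientation induced on the facet changes sign with the direction of the contracted edges. Hence, for each $\Ga'$, the boundary terms in the Stokes formula cancel by (\ref{comm}).

Write $\ell=\ell^{st}+\ell^{tail}$, where $\ell^{tail}$ is the total length of the trees of genus zero vertices which disappear in $\Ga^{st}$. The term with $\rd\ell^{st}$ gives $\Phi(\delta\om)$. The form $\om_\Ga$ has degree $r-2$ and does not involve $y_v$ for $v$ in these trees. So the term with $\rd\ell^{tail}$ vanishes unless the trees consist of a single vertex $v$. This vertex has genus zero and is attached by a single edge $e$.

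In that case $C_\Ga=\R_{\geq0}\times C_{\Ga\setminus v}$. The integral of $\psi_{s_v}^{d_v}$ at $v$ equals $1$ if $v$ has $d_v+1$ legs besides $s_v$, and is zero otherwise. There are two possibilities.
\begin{itemize}
\item These legs form a subset $I\subset[n]$. Then $e$ leaves $v$, $k_e=a_I$, and integrating $e^{-\ell_e}\rd\ell_e$ gives the sign $(-1)^v$.
\item They form a set $I\sqcup\{0\}$. Then $e$ enters $v$, $k_e=a_{I^c}$, and the sign is $(-1)^{v+1}$.
\end{itemize}
By (\ref{Dd}), the term with $\rd\ell^{tail}$ is $\sum_v(-1)^vD_{d_v}\Phi(\om)(d_1,\ldots,\widehat{d_v},\ldots,d_r)$.
\end{proof}

\subsection{One-vertex integrals} Put
$$
I^\nu_{g,d}=\Phi(x^\nu_g)(d)=\int_{\DR_g(0,a_0,\ldots,a_{d+\nu})}\psi_s^d\,x_g^\nu ,
$$
where $s$ is the point of weight zero. For disjoint non-empty sets $I,J$ with $|I|+|J|=d+1$ put $w_{I,J}=(|I|-1)!\,(|J|-1)!/d!$.

\subsubsection{\bf Proposition}\label{vertex} {\it One has
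$$
I^0_{g,d}=c_g\sum_{\{I,J\}}w_{I,J}\,a_J^{2g},\qquad
I^1_{g,d}=c_g\sum_{l}\sum_{\{I,J\}}w_{I,J}\,\frac{a_I^{2g+1}+a_J^{2g+1}}{a_l}+\text{\rm remainder}.
$$
The pairs $\{I,J\}$ are unordered. They partition $\{0,\ldots,d\}$ in the first formula and $\{0,\ldots,d+1\}\setminus\{l\}$ in the second. The remainder is a linear combination, with coefficients depending on $g$, of terms $q(a)\,a_J^{2g-\deg q}$, where $q$ runs over a finite set of homogeneous polynomials independent of $g$.}

\begin{proof}
Theorem \ref{chain}, applied to the cocycle $x_g^\nu$, gives $D_1I^\nu_{g,d}=D_dI^\nu_{g,1}$. Moreover $I^\nu_{g,d}$ vanishes at $a=0$, since $\la_g^2=0$. As $\ker D_1=\Q[u]$, these two properties determine $I^\nu_{g,d}$ from $I^\nu_{g,1}$. We exhibit a family with the same properties.

For $H\in\cA_{n+1}$, call the {\it symbol} of $\int H\,\rd x$ the restriction of the polynomial $H(a_0,\ldots,a_n)$ to $\sum a_i=0$. It is an element of $\cA_n$. By (\ref{Dd}), taking symbols turns $\p_d$ into $D_d$.

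Think of $u$ as a periodic function and consider two points $x$ and $x+s$. Let $\nabla_0$ and $\nabla_1$ be the derivatives with respect to these points, and put
$$
U=u(x),\qquad V=u(x+s),\qquad \mathcal I=\int_x^{x+s}u,\qquad A=\mathcal I-\tfrac s2(U+V).
$$
The derivation $\cL_\phi=\p_\phi-\phi(U)\nabla_0-\phi(V)\nabla_1$ kills $U$ and $V$, and
$$
\cL_\phi s=\phi(U)-\phi(V),\qquad \cL_\phi A=\int_U^V\phi-\tfrac12(V-U)(\phi(U)+\phi(V)).
$$
Both expressions are polynomials in $U,V$ divisible by $V-U$. Let $\Psi_k(s)$ be the $k$-th derivative of the Dirac delta function, write $U'=\nabla_0U$ and $V'=\nabla_1V$, and set
$$
H^\nu_\phi=\iint\frac{\cL_\phi(\Psi_{2g-3+\nu}A^\nu)}{V-U}\,U'V'\,\rd s\,\rd x .
$$
Integration by parts gives $\p_\phi\iint fU'V'=\iint(\cL_\phi f)U'V'$. The operators $\cL_\phi$ commute on functions of $s,A,U,V$. Hence $\p_eH^\nu_{\phi_d}=\p_dH^\nu_{\phi_e}$.

Let $B_d(U,V)$ be the polynomial divisible by $UV$ with $\p_U\p_VB_d=\phi_d[U,V]$. Integrating by parts at both points we get
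\begin{equation}\label{HB}
H^0_{\phi_d}=\iint B_d\,\Psi_{2g},\qquad H^1_{\phi_d}=\iint B_d\,\mathcal I\,\Psi_{2g+1}+\ldots,
\end{equation}
where the omitted terms do not involve $\mathcal I$. The symbols of (\ref{HB}) are $2/c_g$ times expressions of the form stated in the Proposition. It remains to check that $I^\nu_{g,1}$ is $c_g/2$ times the symbol of $H^\nu_{\phi_1}$.

For $\nu=0$ this follows from (\ref{two}) and the dilaton equation. So the first formula is proved.

Let $\nu=1$. On $\bM_{g,3}$ the pull-back of $\kappa_1$ from $\bM_g$ equals $\kappa_1-\sum\psi_i+\delta_0$, where $\delta_0$ is the sum of the divisors with a rational tail. We integrate these three terms against $\la_g\la_{g-1}\DR_g(a_0,a_1,a_2)$. The first gives $I^0_{g,2}=\frac{c_g}2p_{2g}$. By (\ref{psi}) and (\ref{two}), the class $\psi_i$ gives
$$
\frac{c_g}{2g}\Big(a_i^{2g}-\frac{2g}{2g+1}\,\frac{p_{2g+1}}{a_i}\Big).
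$$
The class $\delta_0$ gives $\frac{c_g}{2g}p_{2g}$. Put $k=2g-1$. The dilaton equation now yields
$$
I^1_{g,1}=c_g\Big(\frac{e_2}{e_3}\,p_{k+2}+\frac{k+2}2\,p_{k+1}\Big).
$$
On the other hand $\cL_{\phi_1}A=0$, so half the symbol of $H^1_{\phi_1}$ is
$$
-\sum_{\mathrm{cyclic}}a_0a_1\Big(\frac{a_0^k+a_1^k}{a_2}+\frac k2(a_0^{k-1}+a_1^{k-1})\Big)
=-\frac{e_2^2}{e_3}\,p_k-\frac k2e_2p_{k-1}+\frac{k+2}2e_3p_{k-2}.
$$
This equals $I^1_{g,1}/c_g$ by Newton's identity $p_{i+2}=e_3p_{i-1}-e_2p_i$.
\end{proof}

\subsubsection{\bf Example} Let $r=2$, $m=0$ and $h=z_1^4z_2^4$. Then $\Phi(\om_h)(1,2)=\pm p_5p_4=\mp10e_2^3e_3$. In this degree the image of $D_1$ and $D_2$ is spanned by $p_9=3e_3^3-9e_2^3e_3$. Hence $[\om_h]\neq0$, and we recover Tommasi's class of weight $6$ in $H^5(\cM_4)$.

\section{\bf A vanishing theorem for the Hopf hierarchy}

\subsection{Neglecting small spaces} We want to ignore graded spaces whose dimension in degree $M$ is $O(M^{r-2})$. For a graded vector space $V$, let $\sT(V)_j$ be the space of sequences of linear maps $\Q^{\oplus\infty}\to V_{M+j}$, $M\geq1$, modulo the sequences of rank $O(M^{r-2})$. Put $\sT(V)=\bigoplus_j\sT(V)_j$.

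The functor $\sT$ is additive, hence exact, and it commutes with shifts of the grading. It kills a homogeneous linear map if and only if the rank of that map in degree $M$ is $O(M^{r-2})$. In particular $\sT(R_k)=0$ for $k<r$. By exactness, $\sT(V)=V\ot_{R_k}\sT(R_k)$ for every finitely generated graded $R_k$-module $V$. Therefore $\sT(R_k)$ is a flat $R_k$-module.

\subsection{Filtration by the number of clusters} Let $\pi=\{I_1,\ldots,I_k\}$ be a set of disjoint non-empty subsets of $[n]$, which we call {\it clusters}. Put $R_\pi=\Q[a_{I_1},\ldots,a_{I_k}]\cong R_k$. Let $L_\pi\subset\Q^n$ be the span of the indicator vectors of the clusters. These subspaces are the flats of the arrangement of hyperplanes $x_i=x_j$ and $x_i=0$.

Let $\Q[x_1,\ldots,x_n]$ act on $R_n$ by $x_i=\p/\p a_i$. For a union $Z$ of flats, let $E_Z\subset\sT(R_n)$ consist of the elements killed by a power of the ideal of $Z$. Then
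$$
E_{L_\pi}=R_n\ot_{R_\pi}\sT(R_\pi),\qquad E_{Z\cap Z'}=E_Z\cap E_{Z'},\qquad E_{Z\cup Z'}=E_Z+E_{Z'}.
$$
The first equality holds because $R_n$ is a polynomial ring over $R_\pi$, and the ideal of $L_\pi$ is generated by the derivatives in the new variables. The second is clear. For the third, note that $R_n$ is the graded dual of $\Q[x]$, so the annihilator of an intersection of homogeneous ideals is the sum of their annihilators. By the Artin--Rees lemma, every power of an intersection of two ideals contains an intersection of their powers.

Let $\cF_k\subset\sT(R_n)$ be the sum of the $E_{L_\pi}$ with at most $k$ clusters, and put $J_k=\sT(R_k)/\cF_{k-1}$. The three equalities give an isomorphism of $R_n$-modules
\begin{equation}\label{gr}
\cF_k/\cF_{k-1}=\bigoplus_{|\pi|=k}R_n\ot_{R_\pi}J_k .
\end{equation}
We have $\cF_{r-1}=0$, and $J_r=\sT(R_r)$ is flat. The exact sequence $0\to\cF_{k-1}\to\sT(R_k)\to J_k\to0$ and (\ref{gr}) show by induction that
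\begin{equation}\label{fd}
\text{the $R_k$-module $J_k$ has flat dimension at most $k-r$ for all $k\geq r$.}
\end{equation}

Taking $\bS_n$-invariants, we get an exhaustive filtration $\cF_k$ of $\widetilde\cA=\bigoplus_n\sT(\cA_n)$. To describe its quotients, put
$$
M_k=\cA\ot\cA_+^{\ot k},\qquad R_k=\Q[b_1,\ldots,b_k],
$$
and let $b_i$ act as $\p$ on the $i$-th copy of $\cA_+$. This is a free $R_k$-module. Send $(f_0\ot\ldots\ot f_k)\ot f\in M_k\ot_{R_k}\sT(R_k)$ to
$$
\sum_{[n]=I_0\sqcup\ldots\sqcup I_k}f(a_{I_1},\ldots,a_{I_k})\prod_{i=0}^kf_i(a|_{I_i}).
$$
This map commutes with $D_d$ if we let $D_d$ act on $M_k$ by
\begin{equation}\label{DM}
D_d=\sum_{i=0}^k\Big(\p_d^{(i)}-\phi_d(u^{(0)})\,\p^{(i)}\Big),
\end{equation}
where the superscript indicates the tensor factor. Hence $D_d$ preserves the filtration, and (\ref{gr}) gives
\begin{equation}\label{grA}
\gr_k\widetilde\cA=(M_k\ot_{R_k}J_k)_{\bS_k}.
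\end{equation}

\subsection{Theorem}\label{van} {\it If an element of $\cF_k\widetilde\cA$ belongs to $\sum_{d=1}^rD_d\widetilde\cA$, then it belongs to $\sum_{d=1}^rD_d\cF_k\widetilde\cA$.}

\smallskip

Write $K(M)=\Lambda(\xi_1,\ldots,\xi_r)\ot M$ for the Koszul complex with differential $\sum\xi_dD_d$, placed in degrees $0,\ldots,r$. The Theorem says that $H^rK(\cF_k\widetilde\cA)\to H^rK(\widetilde\cA)$ is injective. By (\ref{grA}) and Maschke's theorem it suffices to prove Claim II below.

\subsubsection{\sf Claim I}\label{cl1} {\it Let $\fp\subset R_k$ be a prime ideal with residue field $\Bbbk$. Then $H^iK(M_k\ot_{R_k}\Bbbk)=0$ for $i<\min(r,\dim R_k/\fp)$.}

\begin{proof}
For $b\in\Bbbk$ put $N_b=(\cA_+\ot\Bbbk)/(\p-b)$. Then $M_k\ot_{R_k}\Bbbk$ is the tensor product of $\cA$ and the modules $N_{b_1},\ldots,N_{b_k}$.

The operator $T=\p/\p u$ acts locally nilpotently on $\cA_+\cong\cA/\Q$, and hence on $N_b$. It satisfies $[T,\p_d]=\p_{d-1}$, where $\p_0=\p=b$. Suppose $b\neq0$ and put $X=\p_1/b$. Then $[T,X]=1$, so $N_b=\Bbbk[X]\ot\ker T$ (Kashiwara's lemma). The operators $E_d=\p_d-b\,\phi_d(X)$ commute with $X$ and satisfy $[T,E_d]=E_{d-1}$ and $E_1=0$. Hence $E_d$ raises the degree in $X$ by less than $d$.

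Let $b_1,\ldots,b_{k'}$ be the non-zero $b_i$. Filter the complex by the total degree in $X_1,\ldots,X_{k'}$, giving $\xi_d$ the degree $-d$. This filtration is exhaustive and bounded below. By (\ref{DM}), the associated graded complex is a direct sum of copies of the Koszul complex of the polynomials
\begin{equation}\label{P}
P_d=\sum_{i=1}^{k'}b_i\,\phi_d(X_i)\in\Bbbk[X_1,\ldots,X_{k'}],\qquad d=1,\ldots,r.
\end{equation}
Its cohomology vanishes below the codimension of the zero locus of the $P_d$.

To estimate this codimension, stratify $\overline\Bbbk^{\,k'}$ according to which coordinates vanish and which coincide. Consider a stratum with $t$ distinct non-zero values, and let $\beta_1,\ldots,\beta_t$ be the sums of the $b_i$ over the corresponding groups of coordinates.
\begin{itemize}
\item If all $\beta_j$ vanish, then $\fp$ contains $t+k-k'$ independent linear forms. So the codimension $k'-t$ of the stratum is at least $\dim R_k/\fp$.
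\item If the number of non-zero $\beta_j$ is between $1$ and $r$, the $P_d$ have no common zero on the stratum, by the Vandermonde determinant.
\item If this number exceeds $r$, the Jacobian matrix of the $P_d$ along the stratum has rank $r$. So their zeros have codimension at least $r$.\qedhere
\end{itemize}
\end{proof}

\subsubsection{\sf Claim II} {\it For $k\geq r$ and $i<r$ one has $H^iK(M_k\ot_{R_k}J_k)=0$.}

\begin{proof}
We compare depth and flat dimension in the standard way. The complex $K(M_k)$ is bounded and consists of free $R_k$-modules. Tensor it with $J_k$ and, in the derived sense, with the minimal injective resolution of $R_k$. The term of degree $c$ in this resolution is the sum of the injective hulls $E(\fp)$ of $R_k/\fp$ over the primes of height $c$. So $K(M_k\ot J_k)$ is an iterated extension, in the derived category, of direct sums of complexes
$$
K(M_k)\ot_{R_k}\Tor_j(E(\fp),J_k)[j-c].
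$$
The module $E(\fp)$ has flat dimension $c$. Together with (\ref{fd}) this gives $j\leq\min(c,k-r)$. Each $\Tor_j(E(\fp),J_k)$ is a union of modules of finite length over the local ring at $\fp$. By Claim I, the displayed complex has no cohomology below the degree
$$
\min(r,k-c)+c-\min(c,k-r)=r.\qedhere
$$
\end{proof}

\section{\bf Proof of Main Theorem \ref{main}}

Put $k=r+m$, and consider the homogeneous linear map
$$
\Omega: W\longrightarrow\cA_n,\qquad \Omega(h)=\Phi(\om_h)(1,2,\ldots,r),\qquad n=\tbinom r2+1+m .
$$
Let $N\subset W$ be the sum of the kernels of the maps (\ref{classes}). By Theorem \ref{chain} we have $\Omega(N)\subset\sum_{d\leq r}D_d\cA$. We shall use this to construct a linear map which has rank $O(g^{r-2})$ on $N_{2g}$ and rank at least $Cg^{r-1}$ on $W_{2g}$.

\subsection{The leading part of $\Omega$}\label{lead} A flow graph has only $r$ vertices. So if it contributes to $\Omega(h)$, it is a tree all of whose vertices have positive genus. Number them as in \S\ref{trees}. The form $\rd L_2\wedge\ldots\wedge\rd L_r$ is non-zero exactly when each vertex $j\geq2$ is adjacent to an earlier one. Hence
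\begin{equation}\label{Om}
\Omega(h)=\sum\pm\,\mathrm{sgn}(d)\prod_ek_e\prod_{j=1}^r\frac{I^{\nu_j}_{g_j,d(j)}}{c_{g_j}} .
\end{equation}
The sum is over such trees, over the distributions of the legs $0,\ldots,n$ among the vertices, and over $d\in\bS_r$. The sign $\pm$ depends only on the tree and on the vertex carrying the leg $0$.

Expand (\ref{Om}) by Proposition \ref{vertex}. A term of $I^0$ splits the vertex $j$ into two nodes joined by a new edge, which we label by $j$. A main term of $I^1$ does the same and attaches the half-edge $l$ to the midpoint of the new edge.

Every resulting summand has the form
$$
h\mapsto q(a)\,f(h)(a_{S_1},\ldots,a_{S_{k'}}).
$$
Here $q$ is a fixed polynomial, $f:W\to R_{k'}$ is a homogeneous linear map, and the sets $S_i\subset[n]$ are pairwise nested or disjoint. Each main term of $I^1$ needs two of these sets, and any other factor needs one. Such a map sends $\sT(W)$ into $\cF_{k'}$, and into $\cF_{k'-1}$ if the $a_{S_i}$ are linearly dependent. Therefore $\Omega$ sends $\sT(W)$ into $\cF_k\widetilde\cA$.

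Modulo $\cF_{k-1}$ we can discard the summands involving a remainder. We can also discard those in which some $l$ belongs to an old edge $e$, because the factor $k_e$ cancels the denominator $a_l$. In the other summands, contract the old edges. We obtain a tree with $r+1$ nodes and edges labelled $1,\ldots,r$. One leg sits at the midpoint of each of the edges $1,\ldots,m$, and the other legs sit at the nodes. Every node may be assumed to carry a leg, for otherwise the $a_{S_i}$ are dependent.

The legs thus fall into $k+1$ groups, one for each node and one for each of the $m$ midpoints. The $k$ groups not containing the leg $0$ are the clusters of the summand. This describes the image of $\Omega$ in (\ref{grA}).

\subsection{A linear functional} From now on we write the variables of $R_k$ as $b_1,\ldots,b_r,b'_1,\ldots,b'_m$. Define an $R_k$-linear map $\epsilon:M_k\to R_k[U_1,\ldots,U_r]$ factor by factor.
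\begin{itemize}
\item On the factor $\cA$, take the constant term.
\item On the factor corresponding to $b_i$, take the first variation at the constant function $U_i$ in the direction $e^{b_ix}$. That is, $f\mapsto\sum_jb_i^j\,(\p f/\p u_j)(U_i,0,0,\ldots)$.
\item On the factor corresponding to $b'_i$, do the same at the constant function $0$.
\end{itemize}
By (\ref{DM}) we have $\epsilon D_d=P_d\,\epsilon$, where $P_d=\sum_{i=1}^rb_i\phi_d(U_i)$.

Consider the tree $\ga^0$ with nodes $0,1,\ldots,r$ in which the edge $j$ joins $j-1$ to $j$, and put the leg $0$ at the node $0$. In (\ref{Om}) it arises only from the path $1,2,\ldots,r$. Let us compute the value $\Pi$ of $\epsilon$ on the corresponding tensor at $b'=0$.

The midpoint legs contribute the factor $1$, up to sign. By (\ref{HB}), the vertex $j$ contributes $\p_UB_{d(j)}(U,V)$, where $U$ and $V$ are the values of $u$ at the nodes $j-1$ and $j$. Attaching the next vertex at the node $j$ replaces this by $\phi_{d(j)}[U,V]\,\p(\ldots)$, where the dots stand for the contribution of the rest of the path.

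Put $\zeta_j=b_j+\ldots+b_r$. At the node $r$ the variation turns $\p_UB_{d(r)}$ into $\phi_{d(r)}[U,V]$. At a node $0<j<r$ it acts either on the vertex $j$ or on the vertex $j+1$. The derivative $\p$ between these vertices then gives $\zeta_{j+1}$ or $\zeta_j$ respectively. Hence, up to sign, $\Pi$ is the coefficient of $\varepsilon_1\cdots\varepsilon_{r-1}$ in
$$
\Delta=\det\Big(\phi_d\big[U_{j-1}+\varepsilon_{j-1}\zeta_{j-1},\ U_j+\varepsilon_j\zeta_{j+1}\big]\Big)_{1\leq d,j\leq r},
$$
where $\varepsilon_j^2=0$ and $U_0=\varepsilon_0=\varepsilon_r=0$.

\subsubsection{\sf Claim III} {\it The element $\Pi$ is non-zero in $Q=\Q(b_1,\ldots,b_r)[U_1,\ldots,U_r]/(P_1,\ldots,P_r)$.}

\begin{proof}
Put $v_j=U_j-U_{j-1}$ and $\tilde v_j=v_j+\varepsilon_j\zeta_{j+1}-\varepsilon_{j-1}\zeta_{j-1}$. We have
$$
P_d=\sum_{j=1}^r\zeta_j\big(\phi_d(U_j+\varepsilon_j\zeta_{j+1})-\phi_d(U_{j-1}+\varepsilon_{j-1}\zeta_{j-1})\big),
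$$
because the two terms with $\varepsilon_j$ cancel. The $j$-th summand is $\zeta_j\tilde v_j$ times the $(d,j)$ entry of our matrix. By Cramer's rule $\tilde v_j\Delta=0$ in $Q[\varepsilon]$.

Let $\Delta_j$ be the coefficient of $\varepsilon_j\cdots\varepsilon_{r-1}$ in $\Delta$. Thus $\Delta_1=\pm\Pi$, and $\Delta_r$ is the value of $\Delta$ at $\varepsilon=0$. The coefficient of $\varepsilon_j\cdots\varepsilon_{r-1}$ in $\tilde v_j\Delta=0$ gives $v_j\Delta_j=-\zeta_{j+1}\Delta_{j+1}$. Hence
$$
v_1\cdots v_{r-1}\,\Pi=\pm\,\zeta_2\cdots\zeta_r\,\Delta_r .
$$
The estimate for (\ref{P}) at $\fp=0$ shows that $P_1,\ldots,P_r$ is a regular sequence. The element $\zeta_1\cdots\zeta_r\Delta_r$ is the determinant of a matrix expressing the $P_d$ through the generators $v_j$ of the maximal ideal. By Wiebe's theorem \cite[\S2.3]{BH} it spans the socle of $Q$, so it is non-zero.
\end{proof}

Consequently there is a homogeneous $\Q[b]$-linear map $\la:\Q[b][U]/(P_1,\ldots,P_r)\to\Q[b]$ with $\la(\Pi)\neq0$. Extend it linearly in $b'$. Applying $\la\epsilon$ after summing over all numberings of the $k$ clusters defines, by (\ref{grA}), a map
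$$
\Lambda:\gr_k\widetilde\cA\longrightarrow J_k
$$
which vanishes on the images of $D_1,\ldots,D_r$. By Theorem \ref{van}, the composition $\Lambda\Omega$ vanishes on $\sT(N)$.

\subsection{Removing the midpoints} Let $\ga$ be a tree with nodes $0,\ldots,r$ and edges labelled $1,\ldots,r$. We regard it as an invertible matrix with entries $0$ and $1$: the $j$-th coordinate of $\ga b$ is the sum of the $b_v$ over the nodes separated from $0$ by the edge $j$. Distinct trees give distinct matrices.

Put $\tilde h=z_1\cdots z_mh$. For $0\leq t\leq m$ and an injection $\sigma:[t]\to[m]$ define a polynomial
$$
\theta_{\ga,\sigma}(h)=\frac1{b'_1\cdots b'_t}\sum_{v_1,\ldots,v_t}\pm\,\tilde h\Big(\ga\big(b+\textstyle\sum_ib_i'\mathbf e_{v_i}\big)\Big).
$$
Here $v_i$ runs over the two ends of the edge $\sigma(i)$, the end closer to $0$ contributes a minus sign, $\mathbf e_1,\ldots,\mathbf e_r$ is the standard basis, and $\mathbf e_0=0$.

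Consider the terms of $\Lambda\Omega$ described in \S\ref{lead}. If a midpoint cluster receives the variable $b_i$, then multiplication by $b_i$ cancels a denominator, so the term is killed by $b_i$ in $J_k$. If the leg $0$ is at a midpoint, the term is killed by $\sum b_i+\sum b_i'$ for the same reason. Every other term is a polynomial multiple of some $\theta_{\ga,\sigma}$ with $t=m$.

Multiply $\Lambda\Omega$ by $\rho=b_1\cdots b_r(\sum b_i+\sum b'_i)$. We obtain a map
$$
\Theta_m=\sum_{\ga,\sigma}q_{\ga,\sigma}\,\theta_{\ga,\sigma}:W\to R_{r+m}
$$
which sends $\sT(N)$ into $\cF_{r+m-1}$. Its coefficient $q_{\ga^0,\mathrm{id}}$ equals $\pm\rho\,\la(\Pi)\neq0$ at $b'=0$.

Suppose that $t\geq1$ and that a map $\Theta_t=\sum q_{\ga,\sigma}\theta_{\ga,\sigma}$, with injections $\sigma:[t]\to[m]$, sends $\sT(N)$ into $\cF_{r+t-1}$. The product $b'_t\theta_{\ga,\sigma}$ is a difference of two terms. They are obtained from $\theta_{\ga,\sigma|_{[t-1]}}$ by the substitution $b\mapsto b+b_t'\mathbf e_v$, where $v$ is an end of the edge $\sigma(t)$. Terms with different $v$ lie in different summands of the decomposition (\ref{gr}) of $\cF_{r+t-1}/\cF_{r+t-2}$.

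On $\sT(N)$ the class of $b_t'\Theta_t$ in this quotient is divisible by $b'_t$, and hence so is its component with $v=t$. The summand containing that component is $J_{r+t-1}[b'_t]$. Reducing modulo $b'_t$, we find that
$$
\Theta_{t-1}=\sum\pm\,q_{\ga,\sigma}|_{b'_t=0}\ \theta_{\ga,\sigma|_{[t-1]}}
$$
sends $\sT(N)$ into $\cF_{r+t-2}$. The sum is over the pairs $(\ga,\sigma)$ for which the node $t$ is an end of the edge $\sigma(t)$.

After $m$ steps we arrive at a map
\begin{equation}\label{Theta}
\Theta_0(h)=\sum_\ga q_\ga(b)\,h(\ga b),
\end{equation}
where the factor $z_1\cdots z_m$ of $\tilde h$ has been absorbed into the polynomials $q_\ga$. For $\ga=\ga^0$ the conditions on $\sigma$ force in turn $\sigma(m)=m$, $\sigma(m-1)=m-1$, and so on. Hence $q_{\ga^0}\neq0$. Since $\cF_{r-1}=0$, the map $\Theta_0$ vanishes on $\sT(N)$. In other words, {\it its rank on $N_{2g}$ is $O(g^{r-2})$}.

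\subsubsection{\sf Claim IV} {\it There is $C>0$ such that the rank of $\Theta_0$ on $W_{2g}$ is at least $Cg^{r-1}$ for large $g$.}

\begin{proof}
Let $H$ be a homogeneous polynomial of degree $2g$ divisible by $(z_1\cdots z_r)^4$. The sum $h$ of its transforms under all sign changes of the variables belongs to $W_{2g}$. The matrices $\ga$ have entries $0$ and $1$, so their products with sign changes are pairwise non-proportional, apart from an overall sign. After the change of variables given by $\ga^0$, the map $H\mapsto\Theta_0(h)$ therefore takes the form
$$
H\mapsto q\,H+\sum_\eta q_\eta\,H\circ\eta,\qquad q\neq0,
$$
where $\eta$ runs over a fixed finite set of non-scalar invertible matrices.

Choose a small box in the hyperplane $z_1=1$ around a general point. We may assume that $q\,z_1\cdots z_r$ has no zeros in the box. We may also assume that for each $\eta$ there is an index $i(\eta)$ such that $z_{i(\eta)}/z_1$ takes disjoint sets of values on the box and on its image under $\eta^{-1}$. Take in the box a rational grid $Y=\{1\}\times Y_2\times\ldots\times Y_r$ with $|Y_i|=K$, and put
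$$
H=H_0\cdot(z_1\cdots z_r)^4\prod_\eta\prod_{y\in Y_{i(\eta)}}(z_{i(\eta)}-yz_1)\circ\eta^{-1}.
$$
Every $H\circ\eta$ vanishes on $Y$, while $qH/H_0$ has no zeros on $Y$. If $K$ is the integer part of a sufficiently small multiple of $g$, then $H_0$ has degree at least $(r-1)K$ and can take arbitrary values on $Y$. So the rank is at least $K^{r-1}$.
\end{proof}

Comparing the two ranks of $\Theta_0$, we get $\dim W_{2g}/N_{2g}\geq Cg^{r-1}-O(g^{r-2})$. The space $W_{2g}/N_{2g}$ is the image of (\ref{classes}), so the Main Theorem follows by Poincar\'e duality. \hfill$\Box$

\end{document}
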